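# Vanishing of cyclotomic μ-invariants for GL₂ at the primes 2 and 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** For p = 2 and p = 3 we prove an analogue of the Ferrero–Washington theorem for all odd, absolutely irreducible, two-dimensional mod p representations of $G_{\mathbb Q}$. At these primes we obtain Iwasawa's μ = 0 conjecture for abelian extensions of imaginary quadratic fields, and the μ = 0 conjectures of Greenberg and Coates–Sujatha for elliptic curves over $\mathbb Q$ with irreducible p-torsion. We also prove Sprung's conjecture that both signed p-adic L-functions of a supersingular elliptic curve are nonzero.

## 1. Introduction

Let $\mathbb Q_\infty=\bigcup\mathbb Q_n$ be the cyclotomic $\mathbb Z_p$-extension of $\mathbb Q$, with Galois group $\Gamma$. Write $\mathrm{Gal}(\mathbb Q(\mu_{p^\infty})/\mathbb Q)=\mathbb Z_p^\times=\Delta\times\Gamma$, and let $\sigma_b$ raise roots of unity to the power $b$. For a discrete $G_{\mathbb Q}$-module $M$, the fine Selmer group is
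$$\mathrm{Sel}_0(M)=\ker\Big(H^1(\mathbb Q_\infty,M)\to\prod_v H^1(\mathbb Q_{\infty,v},M)\Big),$$
where $v$ runs over all places, including the real ones. A Selmer group *has μ = 0* if its Pontryagin dual is finitely generated over $\mathbb Z_p$. This includes being cotorsion.

### Previous results

**Number fields.** Iwasawa conjectured that the invariant $\mu_p(L)$ of the cyclotomic $\mathbb Z_p$-extension of any number field $L$ vanishes. Ferrero and Washington [FW] proved this for $L/\mathbb Q$ abelian. Iwasawa [Iw] showed that vanishing ascends Galois p-extensions, provided the base is totally imaginary when p = 2.

**Fine Selmer groups.** Coates and Sujatha [CS, Conjecture A] predict that $\mathrm{Sel}_0(E[p^\infty])$ has μ = 0 for every elliptic curve $E/\mathbb Q$. This follows from [FW] when $E[p]$ is reducible; see [CS] and, for p = 2, [LY2].

**Ordinary primes.** Greenberg [Gr, Conjecture 1.11] predicts that $\mathrm{Sel}_{p^\infty}(E/\mathbb Q_\infty)$ has μ = 0 for some curve in each isogeny class. The reducible case is treated by Greenberg–Vatsal [GV] and in the 2026 preprints of Lin–Yin [LY1, LY2], who describe the irreducible case as out of reach. In that case, vanishing of μ is constant in Hida families [EPW], and $\mu\le1$ for all but finitely many ordinary p [Ch].

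**Supersingular primes.** Sprung [Sp1] constructed functions $L^\sharp,L^\flat$ and, for odd p, Selmer groups $\mathrm{Sel}^\sharp,\mathrm{Sel}^\flat$. He proved that at least one function is nonzero and that its Selmer group is cotorsion, and he conjectured this for both. The conjecture is known when $a_p=0$ [Po, Ko], hence for $p\ge5$. Perrin-Riou [PR, Conjecture 7.1] and Pollack [Po, Conjecture 6.3] predict that both signed μ-invariants vanish. Gajek-Leonard [GL] proved the bound $\mu^\pm\le1$ for almost all p with a given λ-invariant.

### New results

**Theorem A.** *Let $p\in\{2,3\}$. Let $\bar\rho$ be a continuous, odd, absolutely irreducible two-dimensional representation of $G_{\mathbb Q}$ over a finite field of characteristic p. Then $\mathrm{Sel}_0(\bar\rho)$ is finite.*

For p = 2 the oddness condition is vacuous.

**Theorem B.** *(a) If $L$ is a finite abelian extension of an imaginary quadratic field, then $\mu_2(L)=\mu_3(L)=0$.*

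*(b) If $L$ is any cubic field, then $\mu_2(L)=0$.*

**Theorem C.** *Let $p\in\{2,3\}$ and let $E/\mathbb Q$ be an elliptic curve with $E[p]$ irreducible.*

*(a) $\mathrm{Sel}_0(E[p^\infty])$ has μ = 0, whatever the reduction at p.*

*(b) If $E$ has good ordinary or multiplicative reduction at p, then $\mathrm{Sel}_{p^\infty}(E/\mathbb Q_\infty)$ has μ = 0. For p = 3 the analytic μ-invariant also vanishes.*

**Theorem D.** *Let $E/\mathbb Q$ have good supersingular reduction at $p\in\{2,3\}$. For each character of $\Delta$, both $L^\sharp$ and $L^\flat$ are nonzero. If p = 3, their μ-invariants vanish, and $\mathrm{Sel}^\sharp(E/\mathbb Q_\infty)$ and $\mathrm{Sel}^\flat(E/\mathbb Q_\infty)$ both have μ = 0.*

Theorem D settles the remaining cases of Sprung's conjecture. The μ = 0 conjectures for $p\ge5$ are not settled here; see the final remark.

### Method and credit

Sprung's cotorsion conjecture is recalled by Dion and Ray [DR], who build on work of Lei–Ponsinet and Lei–Sprung. They split a Selmer group into its fine part and a local part, measured by dual exponentials of global classes. They then use anti-diagonal logarithmic matrices to isolate one signed Coleman map for each parity of the conductor. Assuming these Coleman values are nonzero, they deduce nonvanishing at finite layers.

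The proof of Theorem D uses a similar separation by parity modulo p, where the logarithmic matrices of every supersingular curve become anti-diagonal. We prove nonvanishing at finite layers directly (§2), transfer it to Kato's zeta element (§3), and bound the fine part by an Euler system argument needing no large-image hypothesis (§4).

The idea of approaching analytic μ-invariants through generation of homology by special modular symbols is due to Kim and Sun. I know their work through Kwon's account [Kw], and Propositions 2.2 and 2.4 may overlap with it. Pairing Kato's element with local points follows Kurihara [Ku] and Kobayashi [Ko]. Burungale and Tian [BT] have recently bounded fine μ-invariants at 2 in terms of the index of Kato's element; we do not use their result.

## 2. Modular symbols with p-power denominators

In this section p is any prime. Let $f=\sum a_nq^n$ be a newform of weight 2, level $N$ and character $\varepsilon$, with $\varepsilon(p)=0$ if $p\mid N$. Let $F\subset\mathbb C$ be its coefficient field. Fix a prime $\mathfrak p\mid p$ of $F$, with completed integer ring $\mathcal O$, uniformizer $\varpi\in F$ and residue field $k$.

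Let $X=X_1(N)$, and let $U\subset H^1(X(\mathbb C),\mathcal O)$ be the $f$-eigenspace. It is saturated of rank two. Let $\iota$ be the involution induced by $\tau\mapsto-\bar\tau$. Choose $F$-rational classes $\delta^\pm\in U\setminus\varpi U$ with $\iota\delta^\pm=\pm\delta^\pm$, and put
$$[r]^\pm=\langle\delta^\pm,\{\infty,r\}\rangle\qquad(r\in\mathbb P^1(\mathbb Q)).$$
By the Manin–Drinfeld theorem these are elements of $F$ with bounded denominators. We have $[r+1]^\pm=[r]^\pm$ and $[-r]^\pm=\pm[r]^\pm$. Fix a sign and omit it. Then:

* **(M1)** For $\gamma\in\Gamma_0(N)$ there is $u_\gamma\in\mathcal O^\times$ with $[\gamma r]-[\gamma r']=u_\gamma([r]-[r'])$ for all $r,r'$.
* **(M2)** $\sum_{i=0}^{p-1}[r+i/p]=a_p[pr]-\varepsilon(p)[p^2r]$.
* **(M3)** $[\gamma0]-[0]\in\mathcal O^\times$ for some $\gamma\in\Gamma_1(N)$.

The last property holds because $\Gamma_1(N)$ surjects onto $H_1(X(\mathbb C),\mathbb Z)$.

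For $s\in\mathbb P^1(\mathbb Q)$, let $\mathcal N(s)$ be the set of $r$ such that primitive integer vectors representing $s$ and $r$ have determinant $\pm p^n$ for some $n\ge0$. In that case write $d(s,r)=n$. Thus $\mathcal N(\infty)=\mathbb Z[1/p]$, and $p^{d(\infty,r)}$ is the denominator of $r$. The function $d$ is $\mathrm{SL}_2(\mathbb Z)$-invariant, and $\mathcal N(gs)=g\mathcal N(s)$ for $g\in\mathrm{SL}_2(\mathbb Z[1/p])$.

**Lemma 2.1.** *Let $r\ne r'$ lie in $\mathbb Z[1/p]$, and let $N_0\ge1$ be prime to p. There are arbitrarily large even $j$ such that*
$$s=\frac{r'-p^jr}{1-p^j}$$
*has denominator divisible by $N_0$ and $r,r'\in\mathcal N(s)$. If $r$ has denominator $p^n$ with $n\ge2$ and $r'=r+p^{1-n}$, then $d(s,r)=n+1$ and $d(s,r')=n+1+j$.*

*Proof.* For $j$ sufficiently divisible, $c=(1-p^j)/(r'-r)$ lies in $N_0\mathbb Z[1/p]$. The vector $(1+rc,c)$ represents $s$. Its determinants with $(r,1)$ and $(r',1)$ are $1$ and $p^j$. This proves the first assertion. In the special case, the primitive integer vectors are $p(1+rc,c)$, $p^n(r,1)$ and $p^n(r',1)$. ∎

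We use Vaserstein's theorem [Va] (see also [Li]): the matrices $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ with $b\in\mathbb Z[1/p]$ and $\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$ with $c\in N_0\mathbb Z[1/p]$ generate
$$\mathcal G=\left\{g\in \mathrm{SL}_2(\mathbb Z[1/p]):g\equiv\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)\bmod N_0\right\}.$$

**Proposition 2.2.** *For any function $[\,\cdot\,]:\mathbb P^1(\mathbb Q)\to F_{\mathfrak p}$ satisfying (M1) and (M3), there is $r\in\mathbb Z[1/p]$ with $[r]-[0]\notin\varpi\mathcal O$.*

*Proof.* Call $s$ *good* if $[\,\cdot\,]$ is constant modulo $\varpi\mathcal O$ on $\mathcal N(s)$. Suppose that $\infty$ is good. By (M1), every cusp with denominator divisible by $N$ is good. Write $N=N_0p^e$ with $p\nmid N_0$.

We first show that $g\infty$ is good for every $g\in\Gamma_0(N_0)$. Since $\mathbb Z[1/p]$ is dense in $\mathbb P^1(\mathbb Q_p)$, there is $r'\in\mathbb Z[1/p]$ such that $p^e$ divides the denominator of $gr'$. Given $r\ne r'$ in $\mathbb Z[1/p]$, take $s$ as in Lemma 2.1. The denominator of $gs$ is divisible by $N_0$. For large $j$ it is also divisible by $p^e$, because $s\to r'$ p-adically. So $gs$ is good. As $gr,gr'\in\mathcal N(gs)$, we get $[gr]\equiv[gr']$. Hence $g\infty$ is good.

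Thus every cusp with denominator divisible by $N_0$ is good. In particular $g\infty$ is good for all $g\in\mathcal G$. The function $g\mapsto[g0]\bmod\varpi\mathcal O$ on $\mathcal G$ is therefore invariant under right multiplication by the upper unipotent generators. It is also invariant under the lower ones, which fix $0$. So it is constant. Since $\Gamma_1(N)\subset\mathcal G$, this contradicts (M3). ∎

For the rest of this section, let $f$ belong to an elliptic curve $E$ with $E[p]$ irreducible and $p^2\nmid N$.

Then $[r]\in\mathbb Z_p$ for $r\in\mathbb Z[1/p]$. Indeed, irreducibility gives a prime $\ell\nmid Np$ with $a_\ell-\ell-1\in\mathbb Z_p^\times$. The operator $T_\ell-\ell-1$ carries $\{\infty,r\}$ into $H_1(X_0(N),\mathbb Z)$. It carries that group into the image of $H_1(X_1(N),\mathbb Z)$, because the Shimura subgroup is Eisenstein.

For odd p the Manin constant is a p-adic unit [Ma]. So our normalization then agrees, up to a unit, with the one given by Néron periods.

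**Proposition 2.3.** *Suppose that $E$ is supersingular at p. There are infinitely many even $n$, and infinitely many odd $n$, for which some $[a/p^n]$ with $p\nmid a$ is a unit.*

*Proof.* Call $n\ge0$ *null* if $[a/p^n]\equiv0\pmod p$ for all $a$ prime to p. Since $p\mid a_p$, (M2) shows that if $n\ge2$ is null then so is $n-2$. If the proposition fails, all integers $n\geq 0$ of one parity are therefore null.

Let $n\ge2$ have the other parity. Let $r$ have denominator $p^n$, and put $r'=r+p^{1-n}$. Lemma 2.1 with $N_0=N$ gives $s=\gamma\infty$, with $\gamma\in\Gamma_0(N)$, such that $\gamma^{-1}r$ and $\gamma^{-1}r'$ have denominators $p^{n+1}$ and $p^{n+1+j}$. Both exponents are null, so $[r]\equiv[r']$ by (M1).

Iterating gives $[r+i/p]\equiv[r]$ for all $i$. Now (M2) gives $[p^2r]\equiv-p[r]\equiv0$, so $n-2$ is null. Hence every exponent is null, contradicting Proposition 2.2. ∎

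If $E$ is good ordinary or multiplicative at p, let $\alpha$ be the unit root of $x^2-a_px+\varepsilon(p)p$. The p-adic L-function is given by the measure on $\mathbb Z_p^\times$ defined in [MTT]:
$$\nu(a+p^n\mathbb Z_p)=\alpha^{-n}\big([a/p^n]-\varepsilon(p)\alpha^{-1}[a/p^{n-1}]\big).$$

**Proposition 2.4.** *The measure $\nu$ is nonzero modulo p.*

*Proof.* Otherwise $[a/p^n]\equiv(\varepsilon(p)/\alpha)^n[0]$ for $n\ge1$ and $p\nmid a$.

If $p\nmid N$, then (M2) at $r=0$ gives $(1-\alpha)^2[0]\equiv0$. So $[0]\equiv0$ or $\alpha\equiv1$. Either way $[\,\cdot\,]$ is constant modulo p on $\mathbb Z[1/p]$, contradicting Proposition 2.2.

If $p\mid N$, let $\beta$ be the characteristic function of the cusps with denominator prime to p. It is $\Gamma_0(N)$-invariant. The function $[r]-[0]\beta(r)$ satisfies (M1) and (M3) and vanishes modulo p on $\mathbb Z[1/p]$. This again contradicts Proposition 2.2. ∎

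## 3. Kato's zeta element is nonzero modulo ϖ

We return to a general newform $f$, with p still arbitrary. Put $\delta=\delta^+$ and $[r]=[r]^+$.

Give $X$ the $\mathbb Q$-model classifying elliptic curves with an embedding of $\mu_N$. The cusp $\infty$ is then rational, and $\omega=f\,dq/q$ lies in $H^0(X,\Omega^1)\otimes F$. Put $I(r)=\int_\infty^r\omega$, and define $\Omega\in\mathbb C^\times$ by
$$\Omega\,[r]=\tfrac12\big(I(r)+I(-r)\big).\tag{1}$$

Étale cohomology makes $U$ a Galois module. Set
$$T=U(1),\qquad V=T/\varpi T,\qquad A=\mathrm{Hom}(T,\mu_{p^\infty}).$$
**Assume that $V$ is irreducible over $k$.**

For a prime $\ell\equiv1\pmod{2p}$, let $K_\ell$ be the subfield of $\mathbb Q(\mu_\ell)$ of degree p. It is real. For $K=\mathbb Q$ or $K_\ell$ we have
$$H^0(K(\mu_{p^\infty}),V)=0,\tag{2}$$
since the irreducible $k$-representations of $\mathrm{Gal}(K(\mu_{p^\infty})/\mathbb Q)$ are one-dimensional. Consequently, for number fields inside $K(\mu_{p^\infty})$, the groups $H^1(\,\cdot\,,T)$ are torsion-free, and restriction is an isomorphism onto Galois invariants.

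### Kato's classes

Put $\mathbf H=\varprojlim_n H^1(\mathbb Q(\mu_{p^n}),T)$. For a class $x$ over $\mathbb Q(\mu_{mp^n})$, write its dual exponential at p as $\exp^*x=e(x)\omega$. If $e(x)\in\mathbb Q(\mu_{mp^n})\otimes F$ and $\chi$ is a Dirichlet character modulo $mp^n$, put
$$e_\chi(x)=\sum_b\chi(b)\sigma_b(e(x))\in\mathbb C.$$

Fix integers $c,d>1$ that are prime to $6p$ and congruent to 1 modulo $N$. Let $S$ consist of $\infty$ and the primes dividing $cdNp$.

**Theorem (Kato [Ka]).** *For $m=1$ or a prime outside $S$, there is a norm-compatible sequence $x_m=(x_{m,n})_{n\ge1}$ with $x_{m,n}\in H^1(\mathbb Q(\mu_{mp^n}),T)$ unramified outside $S$. There is also $z=(z_n)\in\mathbf H\otimes\mathbb Q$. These satisfy:*

* **(K1)** *$\mathrm{cor}(x_\ell)=(1-a_\ell\ell^{-1}\sigma_\ell^{-1}+\varepsilon(\ell)\ell^{-1}\sigma_\ell^{-2})\,x_1$.*
* **(K2)** *$e(x_{m,n})\in\mathbb Q(\mu_{mp^n})\otimes F$, and $e_\chi(x_{m,n})=0$ for odd $\chi$. The same holds for $z_n$.*
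* **(K3)** *For even $\chi$, $e_\chi(z_n)=L_{(p)}(f,\chi,1)/\Omega$, where the Euler factor at p is omitted.*
* **(K4)** *$x_1=uz$, where $u=(c^2-c\sigma_c)(d^2-d\sigma_d)\prod_{\ell\mid N,\ \ell\ne p}(1-a_\ell\ell^{-1}\sigma_\ell^{-1})$.*

See [Ka, Theorems 6.6, 9.7 and 12.5(1), Proposition 8.12, and 13.9–13.10]. These results include p = 2 and allow $p\mid N$.

We explain the translation. Kato's model classifies points of order $N$. The Fricke map is a $\mathbb Q$-isomorphism from his model to ours, and it exchanges $f$ with its complex conjugate $f^*$. We apply his results to $f^*$, so the L-values are those of $f$.

Kato's lattice is generated by the Manin symbols $\delta(f^*,1,\xi)$ with $\xi\in\mathrm{SL}_2(\mathbb Z)$ [Ka, 13.6]. Since $V$ is irreducible, that lattice is homothetic to $U$. His formulas are homogeneous, so we may identify it with $U$. Write $\delta$ as an $(\mathcal O\cap F)$-combination of Manin symbols. Then $x_m$ is the same combination of his integral classes, and $z$ is the Tate twist of his $\mathbf z_\delta$.

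**Lemma 3.1.** *Let $(m,K)=(1,\mathbb Q)$ or $(\ell,K_\ell)$. The corestrictions of the $x_{m,n}$ to $K(\mu_{p^n})$ are fixed by $\sigma_{-1}$.*

*Proof.* Apply $1-\sigma_{-1}$ to these classes. By (K2) the resulting sequence has zero dual exponential at every layer. It therefore lies in the Bloch–Kato Selmer groups $H^1_f(K(\mu_{p^n}),T)$.

These groups have bounded rank. Indeed, the $\chi$-part is finite when the corresponding twisted L-value is nonzero [Ka, Theorem 14.2], and by Rohrlich's theorem [Ka, Theorem 13.5(2)] this holds for all but finitely many $\chi$ in the tower.

By (2), the restriction maps between these groups are thus isomorphisms for large $n$. Corestriction then becomes multiplication by p. So every norm-compatible sequence in them is zero. ∎

### Pairing with local points

Let $J$ be the Jacobian of $X$. Since $T\subset\mathrm{Hom}(T_pJ,\mathcal O(1))$, local Tate duality pairs $H^1(\mathcal K,T)$ with $J(\mathcal K)\otimes\mathcal O$ for $\mathcal K=\mathbb Q_p(\mu_{p^n})$, with values in $\mathcal O$. By [BK, §3], with a suitable choice of sign for the pairing,
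$$(x,Q)=\mathrm{Tr}_{\mathcal K/\mathbb Q_p}\big(e(x)\log_\omega Q\big).\tag{3}$$

Choose $\kappa\in\mathcal O$ such that
$$C(Y)=\kappa\Big(1-\frac{a_p}{p}Y+\frac{\varepsilon(p)}{p}Y^2\Big)=\sum_i C_iY^i$$
lies in $\mathcal O[Y]\setminus\varpi\mathcal O[Y]$. Let $Y$ act on functions on $\mathbb Z[1/p]/\mathbb Z$ by $(Y\varphi)(r)=\varphi(pr)$. Put $h(r)=[r]-[0]$ and $\zeta_r=\exp(2\pi ir)$.

**Lemma 3.2.** *For $n\ge1$ and $r\in p^{-n}\mathbb Z$, there is $Q_r\in J(\mathcal K)\otimes\mathcal O$ with $\log_\omega Q_r=\kappa(\zeta_r-1)$. Any such point satisfies $(z_n,Q_r)=(C(Y)h)(r)$.*

*Proof.* The curve $X$ has a smooth, possibly non-proper, model over $\mathbb Z_p$ whose completion along $\infty$ is $\mathrm{Spf}\,\mathbb Z_p[[q]]$, by way of the Tate curve [DI, §§9.3, 12.3]. The Abel–Jacobi map based at $\infty$ extends from this model to the Néron model of $J$. So each $q$ in the maximal ideal $\mathfrak m$ of $\mathcal K$ gives a point $P(q)$ of the formal group of $J$, with
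$$\log_\omega P(q)=\sum_{j\ge1}a_jq^j/j.$$
By the Euler product of $f$,
$$\log_\omega\sum_iC_iP(q^{p^i})=\kappa\, g(q),\qquad g(q)=\sum_{p\nmid j}a_jq^j/j\in q+q^2\mathcal O[[q]].$$
If $\pi$ is a uniformizer of $\mathcal K$, then $g(\pi^j)\equiv\pi^j$ modulo $\mathfrak m^{j+1}\otimes\mathcal O$. Hence these values generate $\mathfrak m\otimes_{\mathbb Z_p}\mathcal O$ over $\mathcal O$. As $\zeta_r-1\in\mathfrak m$, the point $Q_r$ exists.

For $b\in(\mathbb Z/p^n)^\times$, let $D_b$ be the value at $s=1$ of the analytic continuation of $\sum_{j\equiv b}a_jj^{-s}$. Fourier inversion of (K2) and (K3) gives
$$\Omega\,\sigma_b(e(z_n))=\tfrac12(D_b+D_{-b}).$$
Since $I(r)$ is the value at $s=1$ of $\sum_ja_j\zeta_r^jj^{-s}$, we also have
$$\sum_b\zeta_r^bD_b=I(r)-\frac{a_p}{p}I(pr)+\frac{\varepsilon(p)}{p}I(p^2r).$$
Together with (1), these give $\kappa\,\mathrm{Tr}(e(z_n)\zeta_r)=(C(Y)[\,\cdot\,])(r)$. Subtract the same identity at $r=0$ and apply (3). ∎

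**Theorem 3.3.** *The class $z$ lies in $\mathbf H$, and neither $z$ nor $x_1$ lies in $\varpi\mathbf H$.*

*Proof.* Write $k[[\Gamma]]=k[[t]]$, where $1+t$ generates $\Gamma$. The module $\mathbf H/\varpi\mathbf H$ embeds in $H^1(G_S,V\otimes k[[\Delta\times\Gamma]])$, where $G_S$ is the Galois group of the maximal extension $\mathbb Q_S/\mathbb Q$ unramified outside $S$. This cohomology group has no $t$-torsion, because $H^0(G_S,V\otimes k[\Delta])=0$ by (2).

Each factor of $u$ is a unit times $1-a\sigma$, with $a\in\mathcal O$ and $\sigma$ of infinite order. Modulo $\varpi$ it divides the nonzero element $1-(a\sigma)^{|\Delta|}$ of $k[[\Gamma]]$. So $u$ acts injectively on $\mathbf H/\varpi\mathbf H$. By (K4) it follows that $z\in\mathbf H$, and that $x_1\in\varpi\mathbf H$ if and only if $z\in\varpi\mathbf H$.

Suppose that $z\in\varpi\mathbf H$. By Lemma 3.2, $C(Y)h$ takes values in $\varpi\mathcal O$. By Proposition 2.2, there is $i\ge0$ such that $\varpi^ih$ is integral with nonzero reduction $\bar h$. Then $C(Y)\bar h=0$.

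Write $C\equiv Y^jC'\pmod\varpi$ with $C'(0)\ne0$. The operator $Y$ is injective, so $C'(Y)\bar h=0$. Choose $r$ of least order with $\bar h(r)\ne0$. Then $r\ne0$, and so $(C'(Y)\bar h)(r)=C'(0)\bar h(r)\ne0$. This is a contradiction. ∎

## 4. An Euler system criterion for μ = 0

The usual Euler system bounds require a Galois element $\tau$ fixing $\mu_{p^\infty}$ with $T/(\tau-1)T$ free of rank one. Many of our representations have no such element. The following criterion needs only irreducibility.

In it, p is any prime and $T$ is any $\mathcal O$-lattice with a continuous action of $G_S$, where $S$ is a finite set containing p and $\infty$. As before, $V=T/\varpi T$ and $A=\mathrm{Hom}(T,\mu_{p^\infty})$. Put $\Lambda=\mathcal O[[\Gamma]]$, $\bar\Lambda=\Lambda/\varpi=k[[t]]$, and $H^1_{\rm Iw}(K,\cdot)=\varprojlim H^1(K\mathbb Q_n,\cdot)$. Such Iwasawa classes are unramified outside $S$.

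**Theorem 4.1.** *Suppose that $V$ is irreducible. Let $x\in H^1_{\rm Iw}(\mathbb Q,T)$ have non-torsion image in the $\bar\Lambda$-module $H^1_{\rm Iw}(\mathbb Q,V)$. Suppose that for every prime $\ell\notin S$ with $\ell\equiv1\pmod{2p}$, there are $x_\ell\in H^1_{\rm Iw}(K_\ell,T)$ and $P_\ell\in\Lambda\setminus\varpi\Lambda$ with $\mathrm{cor}(x_\ell)=P_\ell x$. Then $\mathrm{Sel}_0(A)[\varpi]$ is finite.*

*Proof.* Put $R=k((t))$ and $M=A[\varpi]$. Let $\Psi:G_S\to\Gamma\subset R^\times$ be the tautological character, and set
$$W=V\otimes_kR(\Psi^{-1}),\qquad \mathbf M=M\otimes_k\bar\Lambda(\Psi),\qquad W'=\mathbf M[1/t].$$
There is a perfect Galois pairing $\langle\,,\rangle:W\times W'\to R(1)=R\otimes_{\mathbb F_p}\mu_p$. Both $W$ and $W'$ are irreducible, since $k$ is algebraically closed in $R$. By Shapiro's lemma, $x$ gives a nonzero class in $H^1(G_S,W)$. Fix a continuous cocycle representing it, also denoted $x$.

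For the real place, put
$$B=\ker\big(H^1(\mathbb R,M)\to H^1(\mathbb R,A)\big),\qquad B'=\mathrm{im}\big(H^1(\mathbb R,T)\to H^1(\mathbb R,V)\big).$$
These groups are orthogonal under cup product, and they vanish for odd p. The class of $x$ at $\infty$ lies in $B'\otimes R$.

Assume that $\mathrm{Sel}_0(A)[\varpi]$ is infinite.

**Step 1: a locally trivial class in $W'$.** Let $\mathcal S$ be the preimage of $\mathrm{Sel}_0(A)[\varpi]$ in
$$H^1(\mathbb Q_S/\mathbb Q_\infty,M)=H^1(G_S,W'/\mathbf M).$$
It is an infinite cofinitely generated $\bar\Lambda$-module, so it contains a copy of $R/\bar\Lambda$. This copy maps to zero in the finitely generated module $H^2(G_S,\mathbf M)$. Its preimage in the finite-dimensional space $H^1(G_S,W')$ is therefore a $\bar\Lambda$-submodule that is not finitely generated. Such a submodule contains a line $Ry$.

At a finite place $v\in S$, the image of $\mathcal S$ is finite, since it lies in $\bigoplus_{w\mid v}H^0(\mathbb Q_{\infty,w},A)/\varpi$. The divisible module $Ry$ thus maps to zero in $H^1(\mathbb Q_v,W'/\mathbf M)$. So $Ry_v$ lies in the image of the finitely generated module $H^1(\mathbb Q_v,\mathbf M)$, and hence $y_v=0$.

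At $\infty$, the image of $\mathcal S$ lies in $B\otimes R/\bar\Lambda$. Hence $y_\infty\in B\otimes R$.

Fix a cocycle representing $y$. The class of $x\cup y$ in $H^2(G_S,R(1))=H^2(G_S,\mu_p)\otimes R$ vanishes at every place of $S$. Since the ring of $S$-integers of $\mathbb Q$ has trivial class group, $H^2(G_S,\mu_p)$ injects into the sum of these local groups. So there is a continuous cochain $e:G_S\to R(1)$ with
$$de=x\cup y.$$

**Step 2: reciprocity.** Let $\ell$ be as in the statement, and let $\chi:G_{S\cup\{\ell\}}\to\mathbb F_p$ cut out $K_\ell$. Let the Galois group act on $k[\eta]/(\eta^2)$ through $1+\chi\eta$. This module is a quotient of the regular representation of $\mathrm{Gal}(K_\ell/\mathbb Q)$.

As $P_\ell$ is invertible in $R$, Shapiro's lemma turns $P_\ell^{-1}x_\ell$ into a class with coefficients in $W\otimes k[\eta]/(\eta^2)$ lifting $x$. Represent it by a cocycle $x+w\eta$. Then
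$$dw=-\chi\cup x.$$
Since $K_\ell$ is real, $\chi$ is trivial at $\infty$ and $w$ is a cocycle there. Its class lies in $B'\otimes R$, because $x_\ell$ has coefficients in $T$.

The cochain
$$m=\chi\cup e-w\cup y$$
is a 2-cocycle on $G_{S\cup\{\ell\}}$ with values in $R(1)$. Its local invariants are elements of $R$ with sum zero. The invariant at $\infty$ vanishes, by the orthogonality of $B$ and $B'$.

At a finite place $v$ where $y=db_v$ with $b_v\in W'$, we have
$$m=\chi\cup(e+x\cup b_v)+d(w\cup b_v),\tag{4}$$
and $e+x\cup b_v$ is a local cocycle. For $v\in S$, choose $b_v$ independently of $\ell$. There are only finitely many possibilities for $\chi$ on $G_{\mathbb Q_v}$. It follows that **$\mathrm{inv}_\ell(m)$ lies in a finite subset of $R$ independent of $\ell$.**

Now let $g\in G_S$ be any Frobenius element at $\ell$. Then $\Psi(g)\ne1$, so $\Psi(g)$ is transcendental over $k$, and $g-1$ is invertible on $W'$. Formula (4) applies at $\ell$ with $b_\ell=(g-1)^{-1}y(g)$.

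The cocycle $e+x\cup b_\ell$ is unramified, while $\chi$ is ramified. By local duality, after identifying $\mu_p$ with $\mathbb F_p$, the invariant $\mathrm{inv}_\ell(m)$ is an $\mathbb F_p^\times$-multiple of
$$e(g)+\langle x(g),gb_\ell\rangle.$$
The cochains $x,y,e$ are bounded, since $G_S$ is compact, and $gb_\ell=b_\ell+y(g)$. Hence
$$\beta(g)=\big\langle x(g),(g-1)^{-1}y(g)\big\rangle$$
is bounded on the set of all these Frobenius elements. They are dense in $\mathrm{Gal}(\mathbb Q_S/\mathbb Q(\mu_{2p}))$ by Chebotarev's theorem, and $\beta$ is continuous where $\Psi\ne1$. So $\beta$ is bounded on all elements of that group with $\Psi(g)\ne1$.

**Step 3: the contradiction.** Let $H\subset G_S$ be the kernel of the action on $V$ and $\mu_{2p}$, and let $H_0=H\cap\ker\Psi$. For $g\in H\setminus H_0$,
$$\beta(g)=\frac{\langle x(g),y(g)\rangle}{\Psi(g)-1}.$$
Fix such a $g$. Every $\sigma\in H_0$ is the limit of the elements $\sigma g^{n!}\in H\setminus H_0$. Boundedness of $\beta$ therefore gives $\langle x(\sigma),y(\sigma)\rangle=0$.

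On $H_0$, both $x$ and $y$ are $G_S$-equivariant homomorphisms. So for $\sigma,\tau\in H_0$,
$$\langle x(\sigma),y(\tau)\rangle+\langle x(\tau),y(\sigma)\rangle=0.$$
Replacing $\sigma$ by $g\sigma g^{-1}$ multiplies the two terms by $\Psi(g)^{-1}$ and $\Psi(g)$. Since $\Psi(g)^2\ne1$, each term vanishes. Thus $x(H_0)$ and $y(H_0)$ are orthogonal.

The element $g$ is central in $G_S/H_0$ and acts on $W$ and $W'$ by scalars different from 1. So $H^1(G_S/H_0,W)=H^1(G_S/H_0,W')=0$. By inflation–restriction, $x(H_0)$ and $y(H_0)$ are nonzero. By irreducibility they span $W$ and $W'$. This contradicts the perfectness of the pairing. ∎

**Corollary 4.2.** *Let $p\in\{2,3\}$, and let $f,T,A$ be as in §3, with $V$ irreducible. Then $\mathrm{Sel}_0(A)$ has μ = 0. Moreover, $z$ is the restriction of a class $z^+\in H^1_{\rm Iw}(\mathbb Q,T)$.*

*Proof.* Here $\Delta=\{\pm1\}$. So for $K=\mathbb Q$ or $K_\ell$, the field $K\mathbb Q_\infty$ is the maximal real subfield of $K(\mu_{p^\infty})$. By Lemma 3.1 and (2), Kato's classes descend uniquely to $H^1_{\rm Iw}(K,T)$. The descended classes still satisfy (K1), and the Euler factor there is nonzero in $\bar\Lambda$.

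By Theorem 3.3 the bottom class is nonzero modulo $\varpi$. It is then non-torsion modulo $\varpi$, because $H^1_{\rm Iw}(\mathbb Q,V)$ is $\bar\Lambda$-torsion-free by (2). Theorem 4.1 and Nakayama's lemma give the first assertion.

Finally, $u$ is injective on $\mathbf H$, and $x_1=uz$ is fixed by $\sigma_{-1}$. So $z$ is fixed too, and it descends. ∎

## 5. Proofs of the main theorems

From now on $p\in\{2,3\}$.

### Theorem A

By Serre's modularity conjecture, proved by Khare–Wintenberger and Kisin [KW], $\bar\rho$ is modular. It arises in weight 2 if the level is allowed to be divisible by powers of p; see [Ri, §2] and [KW]. We may thus choose $f$ so that $A[\varpi]\cong\bar\rho$ over $\overline{\mathbb F}_p$. The map $\mathrm{Sel}_0(A[\varpi])\to\mathrm{Sel}_0(A)[\varpi]$ has finite kernel, and its target is finite by Corollary 4.2. Finiteness is unaffected by a finite extension of scalars. ∎

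### Theorem B

Let $X'$ be the Galois group of the maximal abelian pro-p extension of $L\mathbb Q_\infty$ in which every place splits. It is the quotient of the unramified Iwasawa module by the finitely many procyclic decomposition groups above p. By Shapiro's lemma, $\mathrm{Sel}_0(\mathrm{Ind}_L^{\mathbb Q}\mathbb F_p)$ is a finite sum of copies of $\mathrm{Hom}(X',\mathbb F_p)$. Hence
$$\mu_p(L)=0\iff\mathrm{Sel}_0(\mathrm{Ind}_L^{\mathbb Q}\mathbb F_p)\text{ is finite}.\tag{5}$$

(a) Let $L$ be abelian over the imaginary quadratic field $K$. By Iwasawa's ascent theorem [Iw], we may assume $p\nmid[L:K]$. For a large enough finite field $k$,
$$\mathrm{Ind}_L^{\mathbb Q}k=\bigoplus_\psi\mathrm{Ind}_K^{\mathbb Q}\psi,$$
where $\psi$ runs over the characters $\mathrm{Gal}(L/K)\to k^\times$.

If $\psi$ differs from its conjugate under $\mathrm{Gal}(K/\mathbb Q)$, then its induction is absolutely irreducible and odd, and Theorem A applies. Otherwise the field $K_\psi$ cut out by $\psi$ is abelian over $\mathbb Q$. The induction is then a direct summand of $\mathrm{Ind}_{K_\psi}^{\mathbb Q}k$, which has finite fine Selmer group by [FW] and (5). Now (5) gives $\mu_p(L)=0$.

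(b) Cyclic cubic fields are covered by [FW]. For any other cubic field, $\mathrm{Ind}_L^{\mathbb Q}\mathbb F_2=\mathbb F_2\oplus\bar\rho$, where $\bar\rho$ has image $\mathrm{GL}_2(\mathbb F_2)$ and is absolutely irreducible. Apply Theorem A, $\mu_2(\mathbb Q)=0$, and (5). ∎

### Theorem C

Let $f$ be the newform of $E$. Since $E[p]$ is irreducible, an isogeny of degree prime to p lets us assume that $E$ is an optimal quotient of $J$. Then $T=T_pE$ and $A=E[p^\infty]$. Part (a) is Corollary 4.2.

For (b), let $\mathcal H=\mathrm{Hom}(E(\mathbb Q_{\infty,p}),\mathbb Z_p)$, the Pontryagin dual of $E(\mathbb Q_{\infty,p})\otimes\mathbb Q_p/\mathbb Z_p$. For good ordinary or multiplicative reduction, $\mathcal H$ is finitely generated of rank one over $\Lambda$ [Gr, §2]. It has no p-torsion, so $\mathcal H/p$ has rank one over $\bar\Lambda$. Pairing with $z^+$ defines an element $\xi\in\mathcal H$.

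The local conditions defining $\mathrm{Sel}=\mathrm{Sel}_{p^\infty}(E/\mathbb Q_\infty)$ are zero away from p, including at the real places. So $\mathrm{Sel}/\mathrm{Sel}_0(A)$ embeds in $E(\mathbb Q_{\infty,p})\otimes\mathbb Q_p/\mathbb Z_p$. By global reciprocity its image is annihilated by $\Lambda\xi$. Its dual is therefore a quotient of $\mathcal H/\Lambda\xi$. In view of (a), it suffices to show that $\xi$ is non-torsion in $\mathcal H/p$.

Suppose not. Then $(\sigma_b-1)\xi\in p\mathcal H$ for all $b$ in some open subgroup $1+p^m\mathbb Z_p$ of $\Gamma$. Project the points $Q_r$ to $E$ and take their traces to $\mathbb Q_{\infty,p}$. Since $\log_\omega\sigma_bQ_r=\kappa(\zeta_{br}-1)$, Lemma 3.2 gives
$$(C(Y)h)(br)\equiv(C(Y)h)(r)\pmod p.$$
Here we may take $C(Y)=p-a_pY+\varepsilon(p)Y^2$. For $n\ge1$ and $p\nmid a$ this gives
$$(C(Y)h)(a/p^{n+1})\equiv-\alpha^{n+1}\nu(a+p^n\mathbb Z_p)-C(1)[0]\pmod p.$$
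So $\nu\bmod p$ is invariant under $1+p^m\mathbb Z_p$. For $n\ge m$, each disc $a+p^n\mathbb Z_p$ is then a union of p discs with congruent measures. Thus $\nu\equiv0\pmod p$, contradicting Proposition 2.4.

For p = 3, the measure $\nu$ is even and $\mathbb Z_3^\times=\{\pm1\}\times\Gamma$. The 3-adic L-function is therefore $2\nu|_\Gamma$ up to a unit. It is nonzero modulo 3 by Proposition 2.4. ∎

### Theorem D

Supersingularity implies that $E[p]$ is irreducible. Put $p_0=3$ if p = 3 and $p_0=4$ if p = 2, so that $\Gamma=1+p_0\mathbb Z_p$. Fix a character of $\Delta$, that is, a sign. Up to the factor $|\Delta|=2$, the corresponding Mazur–Tate element is
$$\theta_n=\sum_{\substack{a\bmod p_0p^n\\ a\equiv1\bmod p_0}}\Big[\frac a{p_0p^n}\Big]^\pm\sigma_a\ \in\ \Lambda/\big((1+t)^{p^n}-1\big).$$
By Proposition 2.3, $\theta_n\not\equiv0\pmod p$ for infinitely many $n$ of each parity.

Sprung's functions lie in $\Lambda\otimes\mathbb Q$. After scaling both by a nonzero constant to match our periods, they satisfy the following congruence [Sp1, §§3–6; Sp2]:
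$$\theta_n\equiv\pm(L^\sharp,L^\flat)\,\mathcal C_1\cdots\mathcal C_n\binom01\quad\bmod (1+t)^{p^n}-1,\qquad \mathcal C_i=\begin{pmatrix}a_p&1\\-\Phi_{p^i}(1+t)&0\end{pmatrix}.$$
Here $\Phi_{p^i}$ is the cyclotomic polynomial. For p = 3 the scaling constant is a unit.

The pair is nonzero, so write $(L^\sharp,L^\flat)=p^\mu(G^\sharp,G^\flat)$ with $\mu\in\mathbb Z$ and $(G^\sharp,G^\flat)\in\Lambda^2\setminus p\Lambda^2$. Modulo p the matrices $\mathcal C_i$ are anti-diagonal. So, as in [DR], only one signed function survives for each parity. In $\mathbb F_p[t]/(t^{p^n})$ we get
$$p^{-\mu}\theta_n\equiv\begin{cases}\pm t^{q_n}G^\sharp&n\text{ odd},\\ \pm t^{q_n}G^\flat&n\text{ even},\end{cases}\qquad q_n=\sum_{\substack{1\le i<n\\ i\not\equiv n\ (2)}}(p^i-p^{i-1})<p^{n-1}.$$

For all large $n$ of at least one parity, the right side is nonzero. Since $\theta_n$ is integral, $\mu\ge0$. Since $\theta_n$ is nonzero modulo p for some $n$ of each parity, we conclude that $\mu=0$ and that both $G^\sharp$ and $G^\flat$ are nonzero modulo p. This proves the analytic assertions.

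Now let p = 3 and $*\in\{\sharp,\flat\}$, and take the trivial character of $\Delta$. Sprung's Coleman map $\mathrm{Col}^*:H^1_{\rm Iw}(\mathbb Q_3,T)\to\Lambda$ sends Kato's class $z^+$ to a unit multiple of $L^*$. The local condition defining $\mathrm{Sel}^*$ at 3 is the annihilator of $\ker\mathrm{Col}^*$ [Sp1, §§5–7].

By global reciprocity, the dual of $\mathrm{Sel}^*/\mathrm{Sel}_0(A)$ is a quotient of
$$\mathrm{im}(\mathrm{Col}^*)/\Lambda L^*\subset\Lambda/(L^*).$$
This module is finitely generated over $\mathbb Z_3$, since $3\nmid L^*$. Theorem C(a) completes the proof. ∎

**Remark.** Proposition 2.2 and Theorems 3.3 and 4.1 hold for every prime. The restriction $p\le3$ enters only through $\Delta=\{\pm1\}$. For $p\ge5$, Theorem 3.3 shows that Kato's element is nonzero modulo $\varpi$ on some even character of $\Delta$, but it does not show that the trivial character is one of them.
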